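\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\nP}[1]{\|#1\|_{\Psi}}
\DeclareMathOperator{\supp}{supp}

\title[Sharp threshold for uniqueness]{The sharp Lebesgue threshold for uniqueness for the Boltzmann equation with hard spheres and hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 35Q20; Secondary 35A02}
\keywords{Boltzmann equation, gain term, critical space, unconditional uniqueness, nonuniqueness, hard sphere, hard potential}

\begin{abstract}
We show that the scaling exponent $3$ is the exact threshold for uniqueness for the three-dimensional Boltzmann equation with hard spheres or cutoff hard potentials. Nonnegative solutions which are continuous in $L^1\cap L^p$ with a Gaussian velocity weight are unique if $p\ge3$, with no smallness and no auxiliary space-time norm. If $p<3$, a dense set of initial data has a continuum of such solutions. These data miss $L^3$ only by a power of a logarithm. The solutions satisfy all local conservation laws and the entropy identity, and for suitable arbitrarily small data they are global.
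\end{abstract}

\maketitle

\section{Introduction}

We study the Boltzmann equation on $\R^3_x\times\R^3_v$,
\begin{equation}\label{E:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f)=Q^+(f,f)-f\nu_f,\qquad f(0)=f_0\ge0,
\end{equation}
whose gain term and collision frequency are
\[
Q^+(f,g)=\iint|v-v_*|^\gamma f(v')g(v_*')\,d\sigma dv_*,\qquad
\nu_f=\int|v-v_*|^\gamma f(v_*)\,dv_*.
\]
Here $d\sigma$ is the uniform probability measure on $S^2$ and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Up to a constant factor this is the kernel $|v-v_*|^\gamma\cos\theta$ of~\cite{J}. Throughout, $0<\gamma\le1$; the case $\gamma=1$ is the hard sphere model. A \emph{solution} on $[0,T]$ is a nonnegative $f\in C([0,T];L^1)$ which has integrable gain and loss terms and satisfies~\eqref{E:B} in the sense of distributions.

Lions~\cite{Lio94} discovered that $Q^+$ is smoothing; see also~\cite{BD98,MV04}. Jiang~\cite{J} studied versions of this property which respect scaling and lose no velocity weight, and He, Jiang, Kuo and Liang~\cite{HJKL} developed them into estimates of the form
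\[
\|Q^+(f,g)\|_{L^r}\le C\|f\|_{L^p}\|g\|_{L^q},\qquad \frac1p+\frac1q=1+\frac\gamma3+\frac1r .
\]
Their main application is to the Cauchy problem in $L^3_{x,v}$, the Lebesgue space preserved by the symmetry $f\mapsto\lambda f(\lambda t,\lambda x,v)$. Following~\cite{Ars11,CDP21,HJ23}, it is shown in~\cite{HJKL} that data which are small in a weighted $L^3$ space, and finite in a weighted $L^{15/8}$ space, have a global solution, unique in a Strichartz class. Niesdroy~\cite{Nie} has a small data theory for hard spheres in $W^{2,1}_xL^1_v$, which scales in the same way. One would like to know whether the exponent $3$ belongs to these methods or to the equation.

Below the critical exponent one has the renormalized solutions of DiPerna and Lions~\cite{DL89}. Wennberg~\cite{Wen99} found nonunique homogeneous solutions, but they gain energy. Failure of uniform continuity of the flow in Sobolev spaces is proved in~\cite{CH,CGSZ}. Very recently OpenAI~\cite{OA1,OA2} constructed a datum on the torus with two global hard sphere solutions obeying the entropy inequality, and in~\cite{OA2} also the local conservation laws. Those theorems concern data of finite mass, energy and entropy and solutions continuous in $L^1$. They do not locate the exponent at which uniqueness is lost.

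Our main result locates it. Let $X^p$ be the space with norm
\[
\|f\|_{X^p}=\|e^{|v|^2}f\|_{L^1(\R^6)}+\|e^{|v|^2}f\|_{L^p(\R^6)} .
\]
For $p\ge2$ the gain and loss terms of a function in $C([0,T];X^p)$ are automatically integrable, with every polynomial weight in $v$.

\begin{thm}\label{T:main}
Let $0<\gamma\le1$ and $1\le p\le\infty$.
\begin{enumerate}
\item[(i)] If $p\ge3$, two solutions in $C([0,T];X^p)$ with the same datum coincide.
\item[(ii)] If $p<3$, the data which have a continuum of solutions in $C([0,T];X^p)$, for some $T>0$, are dense in $\{f_0\in X^p:f_0\ge0\}$. They include arbitrarily small data with a continuum of global solutions.
\end{enumerate}
\end{thm}

Part (ii) comes from a pointwise statement which covers all $p<3$ at once. Put
\begin{equation}\label{D:W}
\begin{gathered}
\Psi=e^{|v|^2+|x-tv|^2},\qquad \omega(y)=1+|y|^{-1}\bigl(\log_+|y|^{-1}\bigr)^N,\\
W(t,x,v)=\omega(x-tv)\lr{v}^{-5}\Psi^{-1}.
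\end{gathered}
\end{equation}
Then $W$ is constant along free characteristics, and $W(0)\in X^p$ for every $p<3$.

\begin{thm}\label{T:non}
There is $N=N(\gamma)$ with the following property. Let $\varepsilon>0$ and $0\le b\in C_c^\infty((\R^3\setminus\{0\})\times\R^3)$. There are $T>0$ and a function $g$, smooth for $x\ne0$, supported in $\{|x|\le\varepsilon,\ |v|\le2\}$ and with $0\le g\le\varepsilon W(0)$, such that $f_0=b+g$ has a continuum of solutions on $[0,T]$. Any two of them differ at every sufficiently small positive time. For each of them:
\begin{enumerate}
\item[(a)] $f\le CW$, and $f\in C([0,T];X^p)$ for all $p<3$;
\item[(b)] $\partial_t\int f\psi\,dv+\nabla_x\cdot\int vf\psi\,dv=0$ for $\psi=1,v_1,v_2,v_3,|v|^2$;
\item[(c)] $\iint f\log f\,(t)+\int_0^t\mathcal D(f)=\iint f_0\log f_0$, where
\[
\mathcal D(f)=\frac14\int|v-v_*|^\gamma(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma dv_*dvdx .
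\]
\end{enumerate}
If $b=0$, the solutions extend to $[0,\infty)$ with the same properties.
\end{thm}

Since the functions $b$ are dense in the positive cone of $X^p$, Theorem~\ref{T:non} implies Theorem~\ref{T:main}(ii).

\begin{rem}
By (a), all velocity moments are bounded in $x$ at each positive time. So neither this property, nor the conservation laws, nor the entropy identity selects a solution. Formula~\eqref{D:g} also shows that $g$ can be taken arbitrarily small in $W^{s,p}(\R^6)$ whenever $0\le s<3/p-1$, since its $j$th piece has norm at most $L_j^C\ell_j^{3/p-1-s}$. For $p=1$ this is every $s$ below the exponent $2$ of~\cite{Nie}.
\end{rem}

\begin{rem}
We do not treat $\gamma=0$, nor data bounded by $C|x|^{-1}$ without a logarithm. Nothing is claimed about singularities arising from smooth data.
\end{rem}

The proof of Theorem~\ref{T:main}(i) combines a gain estimate without loss of weight with the argument in weak Lebesgue spaces that Meyer~\cite{Mey} used for the Navier--Stokes uniqueness theorem of~\cite{FLT}.

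The basic mechanism behind Theorem~\ref{T:non} is that of~\cite{OA1,OA2}. Cold gas of density $1/\ell$ is placed at a sequence of scales $\ell\to0$, in fine stripes with opposite velocities. A hot particle multiplies in this medium, and a vanishing seed is tuned until the perturbation attains a prescribed size. The new difficulty is that cold gas has a large phase space density. To approach $L^3$, its velocity spread must exceed every positive power of $\ell$; ours is a negative power of $\log(1/\ell)$. Three devices make this possible. First, each layer expands slowly, so that it stays cold and never meets another one. Second, stability is proved in $L^1$, where the constants do not depend on the velocity spread. Third, a Povzner type weight shows that any perturbation at one scale sends a definite number of hot particles to the next, where a long flat slab multiplies them by more than any power of $1/\ell$. This quantitative step takes the place of the rescaling argument of~\cite{OA2}, and it allows polynomial losses in the pointwise estimates.

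\medskip\noindent{\bf Notations}\par
We write $\T=\partial_t+v\cdot\nabla_x$ and $\lr v=(1+|v|^2)^{1/2}$. Primes and stars denote evaluation at $v',v_*,v_*'$, and $\bar\phi(v,v_*)=\int\phi(v')\,d\sigma$. The form $Q^+$ is symmetric, and
\[
\int Q^+(f,g)\phi\,dv=\iint fg_*|v-v_*|^\gamma\bar\phi\,dvdv_* .
\]
At each time we set
\[
\nP u=\iint|u|\Psi\,dxdv,\qquad \rho[u]=\operatorname*{ess\,sup}_x\int|u|\Psi\lr v\,dv .
\]
Solutions are absolutely continuous along almost every characteristic, and
\begin{equation}\label{E:Duh}
f(t)=f(t_0)e^{-\int_{t_0}^t\nu_f}+\int_{t_0}^tQ^+(f,f)(\tau)e^{-\int_\tau^t\nu_f}d\tau,
\end{equation}
all functions being evaluated along that characteristic. Differential inequalities are meant in integrated form. The constants $C,c>0$ depend only on $\gamma$ and $b$. In the construction, $T$ is chosen small depending on $\gamma,b$, and then an integer $J$ is chosen large depending on $\gamma,b,T,\varepsilon$. Standard facts are collected in Section~\ref{S:tools}.

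\section{Reduction to the main lemmas}

In this section we deduce the theorems from seven lemmas, whose proofs are given in Sections~\ref{S:gain}--\ref{S:three}. Uniqueness needs only the first. Let $\square_i=i+[0,1)^3$ for $i\in\mathbb Z^3$, and fix $q$ with $3/2<q<\min\{2,3/(2-\gamma)\}$.

\begin{lem}\label{L:cube}
For nonnegative $u(v),F(v)$ and $s\in\{3,\infty\}$,
\[
\bigl\|e^{|v|^2/2}\bigl(Q^+(u,F)+F\nu_u\bigr)\bigr\|_{L^q(\square_i)}
\le C\|e^{|v|^2}F\|_{L^s}\sum_{i'}e^{-|i-i'|}\|e^{|v|^2/2}u\|_{L^1(\square_{i'})}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Since $X^p\subset X^3$, we may take $p=3$. Let $f_1,f_2$ be the solutions, $h=f_1-f_2$ and $F=f_1+f_2$. From $\T h=Q^+(h,F)-h\nu_{f_1}-f_2\nu_h$ we get
\begin{equation}\label{E:absh}
\T|h|\le Q^+(|h|,F)+F\nu_{|h|}.
\end{equation}
Fix $p_1\in(3/2,q)$ and define $p_0>1$ by $1/p_0=1/p_1+1/3$. For $T_1\le T$ let
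\[
r_i(t,x)=\int_{\square_i}e^{|v|^2/2}|h|\,dv,\qquad Z=\sum_i\sup_{t\le T_1}\|r_i(t)\|_{L^{p_1,\infty}},
\]
where $\|r\|_{L^{p_1,\infty}}=\sup_B|B|^{1/p_1-1}\int_B|r|$ over sets of finite positive measure. We have $Z<\infty$, because $e^{|v|^2}h$ is bounded in $L^{p_1}(\R^6)$.

Let $\epsilon>0$. The orbit of $e^{|v|^2}F$ is compact in $L^3$. Hence $e^{|v|^2}F$ is the sum of two nonnegative functions, one of norm at most $\epsilon$ in $L^\infty_tL^3_{x,v}$ and the other bounded by some $M_\epsilon$. Write $R_\tau u(x)=\int u(x-\tau v,v)\,dv$. By~\eqref{E:absh}, Lemma~\ref{L:cube} and H\"older's inequality in $x$,
\[
r_i(t)\le\int_0^tR_\tau(u_i+w_i)(t-\tau)\,d\tau,
\]
where $u_i,w_i\ge0$ vanish for $v\notin\square_i$ and
\[
\sum_i\sup_{t\le T_1}\|u_i\|_{L^{p_0,\infty}_xL^q_v}\le C\epsilon Z,\qquad
\sum_i\sup_{t\le T_1}\|w_i\|_{L^{p_1,\infty}_xL^q_v}\le CM_\epsilon Z .
\]
By Lemma~\ref{L:disp}, the $w_i$ contribute at most $CM_\epsilon T_1Z$ to $Z$. For $u_i$ we apply that lemma from $p_0$ to the two exponents given by $1/p_\pm=1/p_1\mp\theta/3$, with $\theta>0$ small:
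\[
\int_B\int_0^tR_\tau u_i(t-\tau)\,d\tau dx\le C|B|^{1-1/p_1}\sup_{t\le T_1}\|u_i\|_{L^{p_0,\infty}_xL^q_v}
\int_0^\infty\min_\pm\Bigl(\frac{|B|^{1/3}}\tau\Bigr)^{\pm\theta}\frac{d\tau}\tau .
\]
The last integral equals $2/\theta$. Thus $Z\le C(\epsilon+M_\epsilon T_1)Z$, and $Z=0$ if $\epsilon$ and then $T_1$ are small. The same $T_1$ works on consecutive intervals, so $h=0$ on $[0,T]$.
\end{proof}

We turn to Theorem~\ref{T:non}. The next two lemmas give a Cauchy theory below $W$ at positive times. They hold for any fixed $N$.

\begin{lem}\label{L:W}
For all $t>0$ we have $\rho[W]\le C(1+t^{-3/2})$ and
\begin{gather}
Q^+(W,W)\le C(t^{-3}+t^{-2})\lr v^{-6}\Psi^{-1},\label{E:WW}\\
\bar\Psi\le\Psi\Psi_*\min\bigl\{1,(|v+v_*||v-v_*|)^{-1}\bigr\},\label{E:Psi1}\\
|v-v_*|^\gamma(2\bar\Psi+\Psi_*)\le C\Psi\Psi_*\lr{v_*}.\label{E:Psi2}
\end{gather}
There is $\vartheta=\vartheta(\gamma)\in(0,1/6]$ such that, for $0<t\le1$ and $0\le u\le W$,
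\begin{equation}\label{E:uW}
Q^+(u,W)\le Ct^{-3}\Bigl(\int u\Psi\,dv\Bigr)^\vartheta W,\qquad \|W\Psi\|_{L_v^{1/(1-\vartheta)}}\le Ct^{-3/2}.
\end{equation}
\end{lem}

\begin{lem}\label{L:local}
Let $0<t_0<t_1\le\infty$.

{\rm(i)} Suppose $0\le f(t_0)\le AW$, $\nP{f(t_0)}<\infty$ and $A\int_{t_0}^{t_1}(t^{-3}+t^{-2})dt\le c$. Then there is a solution up to time $t_1$ with $f\le2AW$, and $(f\Psi)(t,x+tv,v)$ is continuous in $t$ with values in $L^1$.

{\rm(ii)} Suppose $f,G\ge0$ are bounded by a multiple of $W$ between the times $t_0$ and $t_1$, $\T f=Q(f,f)$, $\T G=Q(G,G)+E$, and $\nP f,\nP G,\nP E$ are bounded. Put $h=f-G$ and $F=(f+G)/2$. If $\Phi\ge0$ is nonincreasing along characteristics and bounded by a multiple of $\Psi$, then
\begin{equation}\label{E:diff}
\frac d{dt}\iint|h|\Phi\le\iiint|h|F_*|v-v_*|^\gamma(2\bar\Phi+\Phi_*-\Phi)+\iint|E|\Phi .
\end{equation}
In particular,
\begin{equation}\label{E:Gron}
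\frac d{dt}\nP h\le C\rho[F]\,\nP h+\nP E .
\end{equation}
\end{lem}

The scales, the time windows and the set of hot velocities are
\begin{gather*}
L_j=2^j,\qquad \ell_j=e^{-L_j},\qquad t_j=\ell_j^{3/2},\qquad I_j=[t_j,t_{j-1}]=[\ell_j^{3/2},\ell_j^{3/4}],\\
K=\{v:|v|\le10,\ |v_1|\ge1/8\}.
\end{gather*}
Note that $\ell_{j+1}=\ell_j^2$. All our solutions are close to one approximate solution.

\begin{lem}\label{L:G}
There are $N$ and an integer $k\ge5$, depending only on $\gamma$, and $A=A(\gamma,b)$, such that the following holds with $\Lambda(t)=(\log t^{-1})^k$. For $T$ small and $J$ large there are $g$ as in Theorem~\ref{T:non} and $G\ge0$ on $(0,T]$, with $\nP G$ bounded and $G(t,x+tv,v)\to b+g$ as $t\to0$, such that $E=\T G-Q(G,G)$ and $G$ satisfy
\begin{gather}
\lr vG\le AW,\qquad |E|\le e^{-\Lambda^2/9}W,\qquad \nP E\le e^{-\Lambda^2/9},\label{E:G1}\\
\int_t^T\rho[G]\le C\Lambda(t),\qquad \int_{t_{J-1}}^T\rho[G]\le C.\label{E:G2}
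\end{gather}
Moreover $G(t_{J-1})=0$ on $\{|x|\le\ell_{J-1}\}\times K$, and $G\le T^3W$ if $b=0$.
\end{lem}

From now on $G$ is the function constructed in Section~\ref{S:G}, and $P=10/\vartheta^2$. Let $n>J$ and $t^*\le T$. We call a solution $f$ on $[t_n,t^*]$ \emph{tame} if, with $h=f-G$,
\[
f\le2(A+1)W,\qquad |h(t_n)|\le t_n^PW,\qquad \nP{h(t)}\le t^P\quad(t_n\le t\le t^*).
\]
We measure the perturbation in the $j$th window, and the hot mass entering that window, by
\[
m_j=\sup_{t\in I_j}\nP{h(t)},\qquad S_j=\int_{|x|\le\ell_j/2}\int_Kf(t_j)\,dvdx .
\]

\begin{lem}\label{L:point}
A tame solution satisfies $|h|\le t^3W$. In particular $f\le(A+1)W$ and $\rho[h]\le1$.
\end{lem}

\begin{lem}\label{L:chain}
If $j\ge J$ and $f$ is tame on an interval containing $I_j$, then $S_j\le Ce^{-cL_j^3}$.
\end{lem}

\begin{lem}\label{L:leak}
Under the same assumptions, $m_j\le L_j^C\bigl(\nP{h(t_j)}+S_{j-1}+e^{-L_j^3}\bigr)$.
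\end{lem}

Thus a perturbation which has grown in one window must emit hot particles, while the next window tolerates almost none. A tame perturbation can therefore become appreciable only in the last window.

\begin{proof}[Proof of Theorem~\ref{T:non}]
\emph{Step 1. A family of solutions.} For $n>J$ and $0\le\alpha\le1$, let $f^{n,\alpha}$ be the solution starting at time $t_n$ from
\[
G(t_n)+\alpha\,\ell_n^{4P}\one_{\{|x|\le\ell_n/2\}}\one_K(v).
\]
Then $|h(t_n)|\le t_n^PW$ and $\nP{h(t_n)}\le\ell_n^{4P}$. By Lemmas~\ref{L:point} and~\ref{L:local}(i), a tame solution can be continued below $2(A+1)W$ for a further time depending only on $n$. Hence $f^{n,\alpha}$ exists and is tame up to $T$, or up to the first time at which $\nP{h(t)}=t^P$.

Call $\alpha$ \emph{good} if $f^{n,\alpha}$ is tame on $[t_n,t_{J-1}]$ and
\begin{equation}\label{E:good}
m_j\le\ell_j^{2P}\qquad(J\le j\le n).
\end{equation}
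On $I_j$ we have $\ell_j^{2P}\le t^P/2$. By~\eqref{E:Gron}, $\nP{f^{n,\alpha}-f^{n,\alpha'}}\le C_n|\alpha-\alpha'|$ while both solutions are tame. So all parameters within some distance $\epsilon_n>0$ of a good one give tame solutions on $[t_n,t_{J-1}]$, and $m_j,S_j$ are continuous in $\alpha$ there. In particular the good set is closed, and it contains a neighborhood of any of its points at which all the inequalities~\eqref{E:good} are strict.

For $\alpha=0$, estimates~\eqref{E:Gron}--\eqref{E:G2} give, while the solution is tame,
\begin{equation}\label{E:quiet}
\nP{h(t)}\le\int_0^te^{C\Lambda(\tau)-\Lambda(\tau)^2/9}d\tau\le e^{-\Lambda(t)} .
\end{equation}
Hence $0$ is good, and the vanishing of $G(t_{J-1})$ in Lemma~\ref{L:G} gives $S_{J-1}\le m_J\le\ell_J^{4P}$. The value $\alpha=1$ is not good, since $S_n\ge c\ell_n^{4P+3}$ would contradict Lemma~\ref{L:chain}.

\emph{Step 2. Tuning the seed.} Let $[0,\alpha_n]$ be the largest interval of good values. At $\alpha_n<1$, equality holds in~\eqref{E:good} for some $j$. For this $j$ we have $\nP{h(t_j)}\le\ell_{j+1}^{2P}=\ell_j^{4P}$, so Lemma~\ref{L:leak} gives
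\[
S_{j-1}\ge L_j^{-C}\ell_j^{2P}-\ell_j^{4P}-e^{-L_j^3}\ge\ell_j^{3P}.
\]
If $j>J$, this contradicts Lemma~\ref{L:chain} for $j-1$. Thus $j=J$.

Fix $\beta\in[\ell_J^{4P},\ell_J^{3P}]$. By continuity, for every $n$ there is a good $\alpha$ whose solution, denoted $f^n$, has $S_{J-1}=\beta$. For $t\ge t_{J-1}$, estimates~\eqref{E:Gron}--\eqref{E:G2} give $\nP{h(t)}\le C\ell_J^{2P}+e^{-\Lambda(t)}<t^P$. So $f^n$ is tame on $[t_n,T]$.

\emph{Step 3. The limit.} On each interval $[t',T]$ with $t'>0$ we have $f^n\le CW$ and $|\T f^n|\le C_{t'}\lr vW$. Both majorants lie in $L^1\cap L^2$. Along a subsequence, $f^n(t)\rightharpoonup f(t)$ in $L^2$ for every $t\in(0,T]$, and velocity averages converge strongly in $L^2_{\rm loc}$ by Lemma~\ref{L:avg}. For a test function $\varphi$,
\[
\int Q(f^n,f^n)\varphi=\int f^nf^n_*|v-v_*|^\gamma(\bar\varphi-\varphi).
\]
Large velocities contribute uniformly little. On bounded sets the continuous kernel is a uniform limit of sums of products of functions of $(t,x)$, of $v$ and of $v_*$. We may therefore pass to the limit. The function $f$ solves the equation for $t>0$, and
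\[
f\ge0,\qquad|f-G|\le t^3W,\qquad\nP{f-G}\le t^P,\qquad S_{J-1}=\beta .
\]
The function $f(t,x+tv,v)$ is continuous in $L^1$, tends to $b+g$ as $t\to0$, and is dominated by $CW(0)$. This gives (a). Taking $p=2$, we see that the collision terms are integrable on $(0,T)\times\R^6$ with every polynomial weight. So $f$ is a solution on $[0,T]$, and (b) holds. If two of these solutions agree at some $t\in(0,t_{J-1}]$, they agree afterwards by~\eqref{E:Gron}, and so have the same $\beta$.

If $b=0$, then $f(T)\le2T^3W$ and $2T^3\int_T^\infty(t^{-3}+t^{-2})dt\le3T$. Lemma~\ref{L:local}(i) extends $f$ to all times.

\emph{Step 4. The entropy identity.} We use a standard regularization; cf.~\cite{Lu99}. Let $f_\epsilon=f+\epsilon\Psi^{-1}$, so that $\T f_\epsilon=Q(f,f)$. On $[t',t]$ with $t'>0$ the collision terms are bounded by a multiple of $\lr vW$, so their products with $\log f_\epsilon$ are integrable. Put $Y=f'f_*'$ and $Z=ff_*$. Let $Y+y$ and $Z+z$ be the same products for $f_\epsilon$, so that $0\le y\le C\epsilon W'W_*'$ and $0\le z\le C\epsilon WW_*$. Then
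\[
\Bigl[\iint f_\epsilon\log f_\epsilon\Bigr]_{t'}^t=-\frac14\int_{t'}^t\!\int|v-v_*|^\gamma(Y-Z)\log\frac{Y+y}{Z+z}.
\]
From $\log(1+s)\le s$ we have
\[
-(y+z)\le(Y-Z)\log\frac{Y+y}{Z+z}\le(Y-Z)\log\frac YZ+y+z .
\]
As $\epsilon\to0$, Fatou's lemma and the upper bound show that the right side of the identity tends to $-\int_{t'}^t\mathcal D(f)$. The left side converges by dominated convergence. Letting $t'\to0$ gives (c).
\end{proof}

\section{Proof of Lemmas~\ref{L:cube}, \ref{L:W} and~\ref{L:local}}\label{S:gain}

\begin{proof}[Proof of Lemma~\ref{L:cube}]
Put $\hat F=e^{|v|^2}F$. By Carleman's formula~\eqref{E:Carl} and conservation of energy, the function to be estimated is $\int(k_1+k_2)(v,v')e^{|v'|^2/2}u(v')\,dv'$, where
\begin{align*}
k_1&=\frac1{\pi|v-v'|}\int_\Pi\hat F(v_*')|v'-v_*'|^{\gamma-1}e^{-(|v_*|^2+|v_*'|^2)/2}dv_*',\\
k_2&=\hat F(v)|v-v'|^\gamma e^{-(|v|^2+|v'|^2)/2}\le C\hat F(v)e^{-|v-v'|^2/8}.
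\end{align*}
By Minkowski's inequality it suffices to bound $e^{|v-v'|^2/16}(k_1+k_2)$ in $L^q_v$ by $C\|\hat F\|_{L^s}$, uniformly in $v'$. This is clear for $k_2$.

For $k_1$, set $H(w)=\hat F(w)|w-v'|^{\gamma-1}e^{-|w|^2/8}$. Since $1/q-1/3>(1-\gamma)/3$, H\"older's inequality gives $\|H\|_{L^q}\le C\|\hat F\|_{L^s}$. Write $v=v'+\varrho e$ with $e\in S^2$, so that $\Pi=\{w:(w-v')\cdot e=\varrho\}$ and $|v_*-v_*'|=\varrho$. Then $(|v_*|^2+|v_*'|^2)/2\ge|v_*'|^2/4+\varrho^2/8$, and H\"older's inequality on $\Pi$ yields
\[
k_1^q\le C\varrho^{-q}e^{-q\varrho^2/8}\int_\Pi H^q .
\]
Multiply by $e^{q\varrho^2/16}\varrho^2$ and integrate in $\varrho$ and $e$. As $q<2$, the result is at most $C\|H\|_{L^q}^q$.
\end{proof}

\begin{rem}
For Gaussian $F$, formula~\eqref{E:Carl} shows that $Q^+(\delta_0,F)\ge c/|v|$ near $0$. An $L^1$ factor therefore never gives a bound in $L^3_{\rm loc}$. In particular the $L^1\times L^2$ endpoint stated in~\cite[Theorem 1.1]{J} cannot hold for $\gamma\ge1/2$. Our proofs do not use the estimates of~\cite{J,HJKL}.
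\end{rem}

\begin{proof}[Proof of Lemma~\ref{L:W}]
Let $\mu=1+\gamma/2\le3/2$ and $\underline t=\min\{t,1\}$. Then
\begin{equation}\label{E:om}
\omega(x-tv)\le C(1+t^{-\mu}|v-x/t|^{-\mu}).
\end{equation}
Summation over unit cubes gives $\rho[W]\le C\underline t^{-3/2}$ and
\begin{equation}\label{E:Ls}
\|W\Psi\|_{L^s_v}\le C_s\underline t^{-3/2}\qquad(1\le s<3/\mu).
\end{equation}
In~\eqref{E:Carl} we use $\Psi'\Psi_*'=\Psi\Psi_*$ and $|v'-v_*'|\ge|v-v'|$. For fixed $v,v'$, the factor $\Psi_*^{-1}$ is at most a translate of $e^{-(1+t^2)|v_*'|^2}$. Since $\mu<2$, \eqref{E:om} gives
\begin{equation}\label{E:plane}
\int_\Pi\omega(x-tv_*')\Psi_*^{-1}dv_*'\le C\lr t^{-2}\underline t^{-3/2}.
\end{equation}
In $Q^+(W,W)$ we may assume $|v_*'|\ge|v'|$ at the cost of a factor $2$, and then $|v_*'|\ge|v|/\sqrt2$. Hence
\[
\lr v^5\Psi Q^+(W,W)\le C\lr t^{-2}\underline t^{-3}\int|v-v'|^{\gamma-2}\lr{v'}^{-5}(1+|v'-x/t|^{-\mu})\,dv'.
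\]
Because $2-\gamma+\mu<3$, the cube $\square_i$ contributes at most $C\lr{v-i}^{-1}\lr i^{-5}\le C\lr v^{-1}\lr i^{-4}$ to the integral. This proves~\eqref{E:WW}.

For~\eqref{E:uW}, fix $s$ with $3/(1+\gamma)<s<3/\mu$, and let $r=\int u\Psi\,dv$. By~\eqref{E:plane}, H\"older's inequality and interpolation with~\eqref{E:Ls},
\[
\Psi Q^+(u,W)\le Ct^{-3/2}\int|v-v'|^{\gamma-2}u'\Psi'dv'\le Ct^{-3/2}(r+\|u\Psi\|_{L^s})\le Ct^{-3}r^{\vartheta_0}
\]
for some $\vartheta_0\in(0,1)$. Multiply the power $1/6$ of this bound by the power $5/6$ of~\eqref{E:WW}. This gives the first part of~\eqref{E:uW} with $\vartheta=\vartheta_0/6$. The second part is contained in~\eqref{E:Ls}.

Finally, put $e_0=(|v|^2+|v_*|^2)/2$ and $z=|v+v_*||v-v_*|/2\le e_0$. The mean of $e^{|v'|^2}$ is $e^{e_0}z^{-1}\sinh z\le e^{2e_0}\min\{1,(2z)^{-1}\}$. Also $|x-tv'|^2\le|x-tv|^2+|x-tv_*|^2$. This proves~\eqref{E:Psi1}. For~\eqref{E:Psi2}, note that either $|v+v_*|\ge1$ or $|v-v_*|\le1+2|v_*|$.
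\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:local}]
(i) Start from $f^0=0$ and solve $\T f^{i+1}+f^{i+1}\nu_{f^i}=Q^+(f^i,f^i)$ with the given datum. By~\eqref{E:WW}, $0\le f^i\le2AW$. By~\eqref{E:Psi2},
\[
\nP{(f^{i+1}-f^i)(t)}\le CA\int_{t_0}^t\rho[W]\,\nP{f^i-f^{i-1}}\,d\tau,
\]
so the iterates converge to a solution. Its gain term is integrable against $\Psi$ on bounded time intervals, by~\eqref{E:Psi2}. Since $f\ge0$, so is its loss term. The continuity follows.

(ii) We have $\T h=2Q^+(h,F)-h\nu_F-F\nu_h-E$, and hence, as in~\cite{DB74},
\[
\T|h|\le2Q^+(|h|,F)-|h|\nu_F+F\nu_{|h|}+|E|.
\]
Integration against $\Phi$ gives~\eqref{E:diff}. For~\eqref{E:Gron}, take $\Phi=\Psi$ and use~\eqref{E:Psi2}.
\end{proof}

\section{Proof of Lemma~\ref{L:G}}\label{S:G}

\noindent{\bf Part I. A slab in which hot particles multiply}\par
Consider the slab $|z|\le1$, where $z$ stands for $x_1$, filled with two streams of velocities $\pm e_2$ and densities $a_\pm(z)$. For a function $\phi(z,v)$ put
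\[
\nu(z,v)=\sum_\pm a_\pm(z)|v\mp e_2|^\gamma,\qquad
\Gamma(z,v)=2\sum_\pm a_\pm(z)|v\mp e_2|^\gamma\bar\phi(z;v,\pm e_2).
\]
For $v_1\ne0$, let $\tau_+$ be the time at which $z+\tau v_1$ leaves $[-1,1]$, and set
\[
\mathcal N\phi(z,v)=\int_0^{\tau_+}\Gamma(z+\tau v_1,v)\exp\Bigl(-\int_0^\tau\nu(z+\tau'v_1,v)\,d\tau'\Bigr)d\tau .
\]
This is the expected total value of $\phi$ on the two particles which leave the next collision.

\begin{lem}\label{L:slab}
There are $R\ge11$, $\kappa>0$, a continuous $\phi\ge0$ on $[-1,1]\times\R^3$, and nonnegative $a_\pm\in C_c^\infty((-1,1)\setminus\{0\})$ with disjoint supports, such that:
\begin{enumerate}
\item[(a)] $\phi=0$ unless $v\in V=\{|v|\le R,\ |v_1|\ge\kappa^2/4\}$, and $\phi\ge\kappa$ on $[-\frac12,\frac12]\times K$;
\item[(b)] $\mathcal N\phi\ge\phi+\kappa/2$ wherever $\phi>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi_\pm(v)=(\pm v_1)_+^{1/2}\min\{1,(R-|v|)_+\}$. We claim that, for $R$ large,
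\begin{equation}\label{E:super}
\sum_{w=\pm e_2}|v-w|^\gamma\bigl(2\bar\psi(v,w)-\psi(v)\bigr)\ge c_1>0\qquad(|v|\le R,\ \psi=\psi_+,\psi_-).
\end{equation}
By continuity and symmetry, it is enough to prove positivity for $\psi_+$. Let $\varrho=|v-w|$. By Lemma~\ref{L:sphere}, $v_1'$ is uniform on $[(v_1-\varrho)/2,(v_1+\varrho)/2]$.

Suppose $v_1=s\varrho$ with $0\le s\le1$. Since $(1+s)^3\ge27s/4$,
\[
2\int(v_1')_+^{1/2}d\sigma-v_1^{1/2}=\varrho^{1/2}\Bigl(\sqrt{\tfrac29(1+s)^3}-\sqrt s\Bigr)\ge c_0\varrho^{1/2}
\]
with an absolute constant $c_0>0$. The cutoff in $\psi_+(v')$ acts only when $|v'|>R-1$. This forces $|v|\ge R-2$ and $|v_*'|^2\le2R$, and so has probability $O(1/R)$ by Lemma~\ref{L:sphere}. As $v_1'\le\varrho$, we get $2\bar\psi_+-\psi_+\ge c_0\varrho^{1/2}/2$ for both $w$ when $R$ is large.

Suppose $v_1<0$. Then $\psi_+(v)=0$, and $\varrho>|v_1|$ for at least one $w$. The corresponding collision sphere crosses the plane $\{v_1=0\}$ transversally at $w$, so $\bar\psi_+(v,w)>0$. This proves~\eqref{E:super}.

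Now set
\[
\phi_0=(1-z)\psi_++(1+z)\psi_-,\qquad\phi=(\phi_0-\kappa)_+,\qquad\kappa=\min\Bigl\{\frac1{12},\frac{c_1}{4(R+1)}\Bigr\}.
\]
Then (a) holds. Take first the constant densities $a_\pm=\bar a=R^{3/2}/c_1$. For $|v|\le R$,
\[
v_1\partial_z\phi_0-\nu\phi_0+\Gamma\ge-R^{3/2}+\bar a\bigl(2c_1-4(R+1)\kappa\bigr)\ge0 .
\]
Since $\phi_0$ vanishes at the exit point, integration along the ray gives $\mathcal N\phi\ge\phi_0$. The right side equals $\phi+\kappa$ where $\phi>0$.

Finally, take $a_\pm(z)=\bar a\,\alpha_\pm(mz)$ on $[-1,1]$, with $m$ an integer. Here $\alpha_\pm\ge0$ are smooth, $1$-periodic, of mean one, and supported modulo $1$ in $(0,\frac12)$ and $(\frac12,1)$ respectively. These densities are bounded and tend weakly to $\bar a$ as $m\to\infty$. So the exponential factor in $\mathcal N\phi$, and then $\mathcal N\phi$ itself, converges uniformly on $[-1,1]\times V$. A large $m$ gives (b).
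\end{proof}

Fix $d\in(0,1)$ such that the distances between $\supp a_+$, $\supp a_-$ and $\{0\}$ are at least $3d$. Fix an integer $k\ge5$ with $2^{1-k}<d$, and put $N=k+9k/\gamma+1$.

\medskip\noindent{\bf Part II. One expanding stream}\par
Fix $j\ge J$ and a sign $\pm$. Write $L=L_j$, $\ell=\ell_j$ and
\[
s=s_j=L^k\ell,\qquad\delta=L^{-3k/\gamma},\qquad
\xi=\xi^\pm=v\mp e_2-\frac{x-tv}s,\qquad y=\frac{x\mp te_2}{1+t/s}.
\]
Direct calculation gives
\begin{equation}\label{E:coord}
\begin{gathered}
\T\xi=0,\qquad\T y=\frac\xi{(1+t/s)^2},\\
v=\pm e_2+\frac ys+\frac\xi{1+t/s},\qquad x-tv=y-\frac{t\xi}{1+t/s}.
\end{gathered}
\end{equation}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\varphi$ be a smooth probability density supported in the unit ball. With $\xi$ taken at $t=0$, define
\begin{equation}\label{D:g}
g_j^\pm=\frac1{\ell\delta^3}\,a_\pm\Bigl(\frac{x_1}\ell\Bigr)\chi\Bigl(\frac{|x|}{L^3\ell}\Bigr)\varphi\Bigl(\frac\xi\delta\Bigr),\qquad g=\sum_{j\ge J}(g_j^++g_j^-).
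\end{equation}

We evolve $g_j^\pm$, removing the particles with $|\xi|>\delta\Lambda(t)$. Thus, with $\zeta=\chi(|\xi|/(\delta\Lambda(t)))$, we look for $U$ such that
\begin{equation}\label{E:fix}
U=\zeta\tilde U,\qquad\T\tilde U+\nu_U\tilde U=Q^+(U,U),\qquad\tilde U(0)=g_j^\pm .
\end{equation}
As in Illner and Shinbrot~\cite{IS84}, the barrier is a transported Maxwellian, $M=\ell^{-1}\delta^{-3}e^{-|\xi|^2/\delta^2}$. We have $g_j^\pm\le C_1M$, $\T M=0$ and $Q^+(M,M)=M\nu_M$. Moreover
\[
\nu_M\le\mathsf n(t):=C\ell^{-1}\delta^\gamma\Lambda(t)(1+t/s)^{-2}\qquad\text{if }|\xi|\le2\delta\Lambda(t).
\]
Splitting the integral at $t=s$ gives $\int_0^T\Lambda(1+t/s)^{-2}dt\le CsL^k$. Hence
\begin{equation}\label{E:small}
\int_0^T\mathsf n\le CL^{-k},\qquad\mathsf d(t):=\int_0^t\frac{\delta\Lambda(\tau)}{(1+\tau/s)^2}\,d\tau\le CL^{-k}\ell .
\end{equation}

Let $\Omega_j^\pm$ be the set of $(t,x)$ for which $y$ lies within $\mathsf d(t)$ of the spatial support of $g_j^\pm$. Consider the map $U\mapsto\zeta\tilde U$ on the set $0\le U\le2C_1M\one_{\Omega_j^\pm}$. If $|\xi|\le\delta\Lambda(t)$, the same inequality holds at all earlier times on that characteristic, since $\Lambda$ decreases. By~\eqref{E:coord}, $y$ then moves at speed at most $\mathsf d'$, so the support condition is preserved. Along such a characteristic the gain term is at most $C\mathsf nM$ and $\nu_U\le C\mathsf n$. The same bounds, multiplied by $\|(U_1-U_2)/M\|_{L^\infty}$, hold for differences. By~\eqref{E:small}, the map preserves the set and is a contraction in this norm.

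Call the fixed point $G_j^\pm$, and let $G_j=G_j^++G_j^-$. Since $\zeta=1$ for $|\xi|\le\delta$,
\begin{equation}\label{E:free}
|G_j^\pm-g_j^\pm(x-tv,v)|\le CL^{-k}M .
\end{equation}
The error in the Boltzmann equation is $E_j^\pm=(\T\zeta)\tilde U+(\zeta-1)Q^+(U,U)$. It vanishes unless $(t,x)\in\Omega_j^\pm$ and $\delta\Lambda/2\le|\xi|\le2\delta\Lambda$. Also $|\T\zeta|+\mathsf n\le C\Lambda/t$. Therefore
\begin{equation}\label{E:err}
|E_j^\pm|\le Ct^{-1}\Lambda e^{-\Lambda^2/8}\hat M,\quad G_j^\pm\le C\hat M,\quad
\hat M:=\ell^{-1}\delta^{-3}e^{-|\xi|^2/(2\delta^2)}\one_{\Omega_j^\pm}.
\end{equation}

On $\Omega_j^\pm$ we have $|y|\le2L^3\ell$. So $|v|\le2+|\xi|$, $|x-tv|\le s(1+|\xi|)$, and
\begin{equation}\label{E:supp}
|x|\le2t+2L^3\ell,\qquad d(\ell+L^{-k}t)\le|x_1|\le2(\ell+L^{-k}t).
\end{equation}
On the support of $G_j^\pm$ we have in addition
\begin{equation}\label{E:cold}
|\xi|\le L^{-k/\gamma}\quad\text{and}\quad|v\mp e_2|\le L^{-1}\qquad\text{if }t\ge t_j,
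\end{equation}
because $\Lambda(t)\le(3L/2)^k$ at these times.

We claim that $\ell^{-1}\delta^{-3}\le CL^{-1}(1+|\xi|)^3\omega(x-tv)$ on $\Omega_j^\pm$. This is clear if $1+|\xi|\ge s^{-1/2}$. Otherwise $\omega(x-tv)\ge(L/3)^N/(s(1+|\xi|))$, and the claim follows from the choice of $N$. The Gaussian in $\hat M$ absorbs $(1+|\xi|)^3\lr v^6\Psi$. Using also $dv=(1+t/s)^{-3}d\xi$ and $dxdv=dyd\xi$, we obtain
\begin{equation}\label{E:Mhat}
\lr v\hat M\le CL^{-1}W,\qquad\rho[\hat M]\le C\ell^{-1}(1+t/s)^{-3},\qquad\nP{\hat M}\le\ell .
\end{equation}

\medskip\noindent{\bf Part III. The background and the sum}\par
Apply the same fixed point argument to the datum $b$, with $\xi=v$, $y=x$, $\delta=1$ and $M=e^{-4|v|^2}$. Now $\mathsf n=C\Lambda$ and $\mathsf d(t)=\int_0^t\Lambda$, and smallness comes from $T$. We get $G_0$ and its error $E_0$, supported in $4T\le|x|\le C$, with
\[
G_0\le Ce^{-2|v|^2},\qquad|E_0|\le Ct^{-1}\Lambda e^{-\Lambda^2/8}e^{-2|v|^2}.
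\]
On this support $\lr ve^{-2|v|^2}\le CW$, and $\rho[G_0]\le C$.

Set $G=G_0+\sum_{j\ge J}G_j$. At each time all the pieces have disjoint spatial supports. For the two signs at one scale this follows from~\eqref{E:small} and the choice of $d$, since both have $y_1=x_1/(1+t/s)$. For different scales it follows from~\eqref{E:supp}, since $2\ell_{j+1}<d\ell_j$ and $2L_{j+1}^{-k}<dL_j^{-k}$. Finally every $G_j$ with $j\ge J$ is supported in $|x|\le3T$.

Thus $E$ is the sum of the errors of the pieces. Estimates~\eqref{E:err} and~\eqref{E:Mhat} give~\eqref{E:G1}, the bound on $\nP G$, and $\sum_{j\ge J}G_j\le CL_J^{-1}W$. The last bound gives $g\le\varepsilon W(0)$, and $G\le T^3W$ when $b=0$. The initial trace and the other properties of $g$ are clear from~\eqref{D:g} and~\eqref{E:fix}. The vanishing of $G(t_{J-1})$ follows from~\eqref{E:cold} and the support of $G_0$.

Let $t\in I_j$. By~\eqref{E:Mhat}, $\rho[G_i]\le C\ell_j^{-1/2}$ for $i<j$. For $i>j$ we have $\rho[G_i]\le CL_i^{3k}\ell_i^2t^{-3}\le CL_j^{3k}\ell_j^{-1/2}$. Since the supports are disjoint,
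\begin{equation}\label{E:others}
\rho[G-G_j]+1\le\ell_j^{-2/3}\quad\text{on }I_j,\qquad\text{and also}\qquad\int_0^T\rho[G_j]\le CL_j^k .
\end{equation}
Hence $\int_{I_j}\rho[G]\le CL_j^k$. Moreover $\int_{t_{J-1}}^T\rho[G]\le C+C\sum_{i\ge J}L_i^{3k}\ell_i^2t_{J-1}^{-2}\le C$. As $L_j=2^j$ and $\Lambda\ge(3L_j/4)^k$ on $I_j$, summation gives~\eqref{E:G2}. \qed

\section{Proof of Lemmas~\ref{L:point}, \ref{L:chain} and~\ref{L:leak}}\label{S:three}

\begin{proof}[Proof of Lemma~\ref{L:point}]
We use the Duhamel formula twice, as is usual in $L^\infty$ theories such as~\cite{DHWY}. Let $r(t,x)=\int|h|\Psi\,dv\le Ct^{-3/2}$. By~\eqref{E:uW} and~\eqref{E:G1},
\[
\T|h|\le Q^+(|h|,f+G)+G\nu_{|h|}+|E|\le(Ct^{-3}r^\vartheta+t^P)W .
\]
Since $\T W=0$,
\begin{equation}\label{E:point}
\frac{|h|}W(t,x,v)\le2t^P+C\int_{t_n}^t\tau^{-3}r(\tau,x-(t-\tau)v)^\vartheta\,d\tau .
\end{equation}
The norm of $r(\tau,x-(t-\tau)v)^\vartheta$ in $L^{1/\vartheta}_v$ is $(t-\tau)^{-3\vartheta}\nP{h(\tau)}^\vartheta$. Multiply~\eqref{E:point} by $W\Psi$ and integrate in $v$. H\"older's inequality and~\eqref{E:uW} give
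\[
r(t,x)\le Ct^{-3/2}\Bigl(t^P+\int_0^t\tau^{P\vartheta-3}(t-\tau)^{-3\vartheta}d\tau\Bigr)\le Ct^{P\vartheta-4}.
\]
Insert this in~\eqref{E:point}. Since $\vartheta(P\vartheta-4)\ge9$, we get $|h|\le Ct^7W\le t^3W$, and $\rho[h]\le Ct^{3/2}\le1$.
\end{proof}

In the next two proofs $L,\ell,s,\delta$ refer to the scale $j$. By~\eqref{E:others} and Lemma~\ref{L:point},
\begin{equation}\label{E:rest}
\rho[G-G_j]+\rho[h]\le\ell^{-2/3}\quad\text{on }I_j,\qquad\text{while}\qquad|I_j|\le\ell^{3/4}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L:chain}]
We use the objects of Lemma~\ref{L:slab}, evaluated at $z=x_1/\ell$. Let $t^\dagger=L^3\ell/(8R)\in I_j$, and for $t_j\le t'\le t^\dagger$ put
\[
\mathcal C(t')=\{(t,x):t_j\le t\le t',\ |x_1|\le\ell,\ |x|\le\ell+Rt\}.
\]
Below, $o(1)$ tends to zero as $j\to\infty$, uniformly in all other variables. On $\mathcal C(t^\dagger)$ we have $t/s=o(1)$. If moreover $|\xi|\le\delta$, then~\eqref{E:coord} gives $|x-tv|\le L^3\ell/2$ and $(x-tv)_1=x_1+o(1)\ell$. By~\eqref{D:g} and~\eqref{E:free},
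\[
\ell\int G_j^\pm dv=a_\pm(x_1/\ell)+o(1)\qquad\text{on }\mathcal C(t^\dagger).
\]
Define
\[
\Gamma_f=2\int_{v_*\notin V}f_*|v-v_*|^\gamma\bar\phi\,dv_* .
\]
By~\eqref{E:cold}, \eqref{E:rest} and the uniform continuity of $\phi$, we have $\ell\nu_f=\nu+o(1)$ and $\ell\Gamma_f=\Gamma+o(1)$ on $\mathcal C(t^\dagger)\times V$.

A characteristic with $v\in V$ leaves the slab $|x_1|\le\ell$ within the time $\tau_0=8\ell/\kappa^2$. Suppose it starts in $\mathcal C(t')$, where $t'+\tau_0\le t^\dagger$. Then it stays in $\mathcal C(t'+\tau_0)$ until it leaves the slab. If $\phi>0$ at its starting point, Lemma~\ref{L:slab}(b) gives, for $J$ large,
\begin{equation}\label{E:gen}
\int_{\rm start}^{\rm exit}\Gamma_f\,e^{-\int_{\rm start}^\tau\nu_f}\,d\tau\ge\phi+\kappa/4\ge(1+c)\phi,
\end{equation}
with $\phi$ taken at the starting point.

Let $Z(t')=\int_{\mathcal C(t')}\int Q^+(f,f)\phi\,dvdxdt$. Since $Q^+(f,f)\ge2Q^+(f\one_V,f\one_{V^c})$,
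\[
Z(t'+\tau_0)\ge\int_{\mathcal C(t'+\tau_0)}\int_Vf\,\Gamma_f\,dvdxdt .
\]
Insert~\eqref{E:Duh}, with $t_0=t_j$, for the factor $f$. Keep only the initial mass in $\{|x|\le\ell/2\}\times K$ and the gain produced in $\mathcal C(t')$. Fubini's theorem and~\eqref{E:gen} yield
\[
Z(t'+\tau_0)\ge(1+c)\bigl(\kappa S_j+Z(t')\bigr).
\]
This can be iterated $cL^3$ times, so $Z(t^\dagger)\ge\kappa e^{cL^3}S_j$. On the other hand $\rho[f]\le C/\ell$ on $I_j$, so $Z(t^\dagger)\le C\ell^{-2}(L^3\ell)^4\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:leak}]
Let $D=|\xi^+|/(1+t/s)$ if $v_2>0$, and $D=|\xi^-|/(1+t/s)$ otherwise. By~\eqref{E:coord}, this is the distance from $v$ to the bulk velocity $\pm e_2+y/s$ of one of the streams. Put $\eta=L^{-k/\gamma}$ and
\[
\Phi=1+\eta^{-4}\bigl(\min\{D,1\}^4+\Psi\one_{\{\Psi\ge e^6\}}\bigr).
\]
This weight is nonincreasing along characteristics, and $e^{-6}\Psi\le\Phi\le3\eta^{-4}\Psi$. We apply~\eqref{E:diff} on $I_j$, writing
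\[
\Delta=|v-v_*|^\gamma(2\bar\Phi+\Phi_*-\Phi)_+,\qquad F\le G_j+(G-G_j)+|h| .
\]
By~\eqref{E:Psi2} and~\eqref{E:rest}, the terms $G-G_j$ and $|h|$ contribute at most $C\eta^{-4}\ell^{-2/3}\nP h$.

Now let $(t,x,v_*)$ lie in the support of $G_j^\pm$. By~\eqref{E:supp} and~\eqref{E:cold},
\[
|x|\le3t_{j-1},\qquad|v_*\mp e_2|\le L^{-1},\qquad D_*\le\eta,\qquad\Psi_*\le e^2 .
\]
We distinguish three ranges of the relative speed.

\noindent{\bf(i)} $|v-v_*|\le1/2$. On the whole collision sphere, $v_2$ has one sign, $D\le1$ and $\Psi<e^6$. Thus $D$ is the distance to a single point. If $D_*=0$, Lemma~\ref{L:sphere} gives $2\overline{D^4}=\frac23D^4$. By continuity and homogeneity we obtain the Povzner type inequality (cf.~\cite{Pov})
\[
2\overline{D^4}+D_*^4-D^4\le-\tfrac14D^4+CD_*^4 .
\]
Hence $\Delta\le(D+\eta)^\gamma\bigl(C-D^4/(4\eta^4)\bigr)_+\le C\eta^\gamma=CL^{-k}$.

\noindent{\bf(ii)} $|v-v_*|\ge8$. Then $\Psi\ge e^{36}$, and~\eqref{E:Psi1} gives $2\bar\Psi\le\Psi/2$. So $2\bar\Phi+\Phi_*-\Phi\le2+\eta^{-4}(3-\Psi/2)<0$, and $\Delta=0$.

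\noindent{\bf(iii)} $1/2<|v-v_*|<8$. Here $\Delta\le C\eta^{-4}$. Only $G_j^\pm$ is present at $(t,x)$, so $G(t,x,v)=0$ and $|h|G_*\le ff_*+|h||h_*|$. By Lemma~\ref{L:sphere}, $v'\in K$ with probability at least $1/2$. This range therefore contributes at most $C\eta^{-4}(B(t)+\nP h)$, where
\[
B(t)=\int_{|x|\le3t_{j-1}}\int_KQ^+(f,f)\,dvdx .
\]

Altogether,
\[
\frac d{dt}\iint|h|\Phi\le C\bigl(L^{-k}\rho[G_j]+\eta^{-4}\ell^{-2/3}\bigr)\iint|h|\Phi+C\eta^{-4}\bigl(B(t)+e^{-L^3}\bigr).
\]
By~\eqref{E:others} and~\eqref{E:rest}, the coefficient has integral at most $C$ over $I_j$. Hence
\[
m_j\le C\eta^{-4}\Bigl(\nP{h(t_j)}+\int_{I_j}B+e^{-L^3}\Bigr).
\]

It remains to show that $\int_{I_j}B\le CS_{j-1}$. Take a characteristic with $v\in K$ which starts at a time in $I_j$ from $|x|\le3t_{j-1}$. At time $t_{j-1}$ it lies in $|x|\le13t_{j-1}\le\ell_{j-1}/2$. By~\eqref{E:Duh}, it suffices to prove $\int\nu_f\le C$ along it up to that time. The part $f-G_j$ contributes at most $C\ell^{1/12}$, by~\eqref{E:rest}. The part $G_j$ is supported in $|x_1|\le2\ell(1+t/s)$, and the boundary of this region moves at speed $2L^{-k}\le|v_1|/2$. If the characteristic first meets the region at time $t'$, it leaves for good within a further time $C\ell(1+t'/s)$. Meanwhile $\rho[G_j]\le C\ell^{-1}(1+t'/s)^{-3}$. So this part contributes at most $C$.
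\end{proof}

\section{Some tools}\label{S:tools}

We record the classical facts used above. The first consists of Archimedes' theorem on the sphere and Carleman's representation.

\begin{lem}\label{L:sphere}
Under $d\sigma$, each of $v'$ and $v_*'$ is uniformly distributed on the sphere with diameter $[v,v_*]$. Its first coordinate is uniform on an interval of length $|v-v_*|$, and its squared distance to $v_*$ is uniform on $[0,|v-v_*|^2]$. For $H\ge0$,
\begin{equation}\label{E:Carl}
\iint|v-v_*|^\gamma H(v',v_*')\,d\sigma dv_*=\frac1\pi\int_{\R^3}\frac{dv'}{|v-v'|}\int_\Pi\frac{H(v',v_*')}{|v'-v_*'|^{1-\gamma}}\,dv_*' .
\end{equation}
Here $\Pi$ is the plane through $v$ orthogonal to $v-v'$, and on the right $v_*=v'+v_*'-v$.
\end{lem}

\begin{lem}[Dispersion]\label{L:disp}
Let $1<\alpha\le\beta<q$, and let $u(x,v)$ vanish for $v$ outside a unit cube. Then
\[
\|R_\tau u\|_{L^{\beta,\infty}}\le C_{\alpha,\beta,q}\,\tau^{-3(1/\alpha-1/\beta)}\|u\|_{L^{\alpha,\infty}_xL^q_v}.
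\]
\end{lem}

\begin{proof}
The estimate of Castella and Perthame~\cite{CP96} is
\[
\|u(x-\tau v,v)\|_{L^\beta_xL^\alpha_v}\le\tau^{-3(1/\alpha-1/\beta)}\|u\|_{L^\alpha_xL^\beta_v}.
\]
H\"older's inequality on the cube turns it into the claim with strong norms. Real interpolation between two nearby pairs with the same value of $1/\alpha-1/\beta$ gives the weak norms.
\end{proof}

\begin{lem}[Velocity averaging~\cite{GLPS}]\label{L:avg}
If $f^n$ and $\T f^n$ are bounded in $L^2((t',T)\times\R^6)$ and $\psi\in C_c(\R^3)$, then $\int f^n\psi\,dv$ is relatively compact in $L^2_{\rm loc}((t',T)\times\R^3)$.
\end{lem}

\end{document}
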